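\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\bT}{\mathbf{T}_{2n,g_n}}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Fold}{\mathrm{Fold}}
\newcommand{\sB}{\mathsf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\cC}{\mathcal C}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corr}[lem]{Corollary}
\newtheorem{conj}[lem]{Conjecture}

\title{\bf Local-global convergence and the isoperimetric profile of random triangulations of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that uniform triangulations with $2n$ faces and genus $\theta n+o(n)$, where $0<\theta<\frac12$, converge in the local-global sense, and that every spin system of finite range on them has a limiting quenched free energy. In particular, their isoperimetric profile, minimum bisection and maximum cut, divided by $n$, have deterministic limits. The main tool is a comparison with configuration models, obtained by cutting the surface along a spanning tree.
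\end{abstract}

\section{Introduction and main results}

\paragraph{Triangulations of high genus.} A \emph{triangulation} is a connected oriented surface obtained by gluing triangles along their sides, with a distinguished oriented edge. Loops and multiple edges are allowed. Throughout, $\theta\in(0,\frac12)$ is fixed, $g_n/n\to\theta$, and $\bT$ is uniform among triangulations with $2n$ faces and genus $g_n$.

Budzinski and Louf \cite{BL} identified the local limit of $\bT$ as one of Curien's Planar Stochastic Hyperbolic Triangulations (PSHT) \cite{Cu}. Budzinski, Chapuy and Louf \cite{BCL} then proved a linear isoperimetric inequality above the scale $\log n$ and deduced that the diameter is logarithmic. Since then, Lions \cite{Li} has shown that typical distances divided by $\log n$ converge, and Lions and Louf \cite{LL} have found expander subgraphs containing nearly all the edges.

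\paragraph{The macroscopic scale.} These results do not give the asymptotic value of quantities that involve a positive fraction of the surface, such as the number of edges one must cut to split it into two halves. In the plane, separators of size $o(n)$ reduce such questions to the local limit. In high genus this fails: two triangulations of half the size, joined along a short cycle, have the same local limit as $\bT$ and are trivial to bisect. We prove that all these quantities converge, whether they are defined by optimising or by summing over colourings.

\paragraph{Local-global convergence.} A \emph{dart} is an oriented edge, or equivalently a side of a triangle. Let $\Sigma$ be a finite set and let $\sigma$ be a $\Sigma$-colouring of the darts of a triangulation $t$. We write $L_r(t,\sigma)$ for the law of the coloured ball of dual radius $r$ around a uniform dart. It is a point of a finite-dimensional simplex $\mathcal P_{r,\Sigma}$. Our first result is convergence in the sense of Bollob\'as and Riordan \cite{BR} and Hatami, Lov\'asz and Szegedy \cite{HLS}.

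\begin{thm}[Local-global convergence]\label{thm:lg}
For all $r$ and $\Sigma$, the random set $\{L_r(\bT,\sigma):\sigma\}$ converges in probability, for the Hausdorff distance, to a deterministic compact subset of $\mathcal P_{r,\Sigma}$ depending only on $\theta,r,\Sigma$.
\end{thm}

The case $|\Sigma|=1$ is local convergence. We deduce Theorem~\ref{thm:lg} from a stronger statement which also counts colourings.

\begin{thm}[Free energies]\label{thm:free}
For every continuous $\psi:\mathcal P_{r,\Sigma}\to\mathbb R$, the quantity
\[\frac1{6n}\log\sum_\sigma\exp\big(6n\,\psi(L_r(\bT,\sigma))\big)\]
converges in probability to a constant depending only on $\theta$ and $\psi$.
\end{thm}

There is no assumption on the sign of the interactions or on the temperature. Spins on vertices are covered too (Corollary~\ref{cor:vertex}).

\paragraph{The isoperimetric profile.} For a set $S$ of faces, let $|\partial S|$ be the number of edges with exactly one side in $S$. Set
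\[I_n(\alpha)=\frac1{2n}\min\big\{|\partial S|:\ S\text{ a set of }\lfloor2\alpha n\rfloor\text{ faces of }\bT\big\}.\]
The next result shows that the inequality of \cite{BCL} has an asymptotically sharp form for macroscopic sets.

\begin{thm}[Isoperimetric profile]\label{thm:iso}
There is a continuous function $I_\theta$ on $[0,1]$, positive on $(0,1)$, such that $\sup_\alpha|I_n(\alpha)-I_\theta(\alpha)|\to0$ in probability.
\end{thm}

These are existence theorems: we obtain no closed formula for the limits.

\paragraph{A description of bounded complexity.} The \emph{edit distance} between two ways of gluing $2n$ triangles is the least number of darts glued differently, over all identifications of the triangles. In a \emph{configuration model}, one starts from triangles with labelled sides and glues the sides uniformly at random, each label being matched with a prescribed label. The local operation $\Fold_R$ is defined in Section~\ref{sec:cut}.

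\begin{thm}[Structure and concentration]\label{thm:struct}
For each $\eps>0$ there are an integer $R$ and configuration models $X_n$, on a finite set of labels independent of $n$, such that for large $n$ one can couple $\bT$ and $\Fold_R(X_n)$ at expected edit distance at most $\eps n$. Moreover, if $G_n$ is $1$-Lipschitz for the edit distance, then $\E|G_n(\bT)-\E G_n(\bT)|=o(n)$.
\end{thm}

\paragraph{Related work.} For sparse random graphs, limits of free energies are usually obtained by interpolation \cite{BGT}, which needs a convexity condition. See \cite{AL} for recent work on the maximum cut. Local-global convergence of random regular graphs was asked for in \cite{HLS} and approached through entropy in \cite{BS,BBS}. We need a version for labelled cubic graphs (Proposition~\ref{prop:general}). Knowing no published proof, we prove it in full.

Several of our tools come from elsewhere. The entropy $F_\infty$ below is a form of Bowen's $f$-invariant \cite{Bo} and of the Bordenave--Caputo entropy \cite{BC}. Folding is the closure of blossoming maps \cite{Sc,Le}, and one-ended forests are used in \cite{CGMT} to turn planar graphs into trees. Lemma~\ref{lem:compare} is a transport inequality in the spirit of Marton \cite{Ma}, and Section~\ref{sec:rewire} borrows the scheme of Otto and Villani \cite{OV}. Section~\ref{sec:max} uses random pinning and the cavity method \cite{Mo,CKPZ}, and the notion of endogeny \cite{AB}.

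\paragraph{Structure and main steps of the paper.} Section~\ref{sec:prel} collects definitions and counting estimates. In Section~\ref{sec:cut} we encode $\bT$ by a locally tree-like labelled graph whose entropy is maximal given its local limit. It then remains to transfer colourings from one subsequence of sizes to all sizes. Section~\ref{sec:rewire} makes a colouring locally Markovian by moving few edges. Section~\ref{sec:max} shows that a configuration model of any large size then retains at least as much entropy when the colours are erased. Section~\ref{sec:proofs} concludes, and Section~\ref{sec:conj} states two conjectures.

\section{Preliminaries}\label{sec:prel}

\subsection{Definitions}

Let $N=6n$. Fix a permutation $b$ of the set $[N]$ of darts, with $2n$ cycles of length three called triangles. A \emph{gluing} is a fixed-point-free involution $a$ of $[N]$, whose orbits are the edges. It defines a possibly disconnected surface whose vertices are the cycles of $ba$. In a \emph{partial gluing}, some darts have no partner and are called \emph{free}. If $\tau(n,g)$ counts triangulations with $2n$ faces and genus $g$, there are $\tau(n,g)(2n)!\,9^n/(6n)$ connected gluings of genus $g$. We regard $\bT$ as a uniform connected gluing of genus $g_n$.

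A \emph{configuration} is a pair $(a,x)$, where $x$ labels the darts by letters of a finite alphabet $A$. Isomorphisms are permutations of $[N]$ commuting with $b$. The distance $d$ between configurations counts the darts whose partner or label differs.

The \emph{tree} is the infinite gluing whose dual graph is the $3$-regular tree, rooted at a dart. A configuration with a uniform root lifts to a random labelling of the tree, whose law is the \emph{empirical law} of the configuration. For random configurations, we write $X_N\Rightarrow\rho$ if the empirical law converges weakly in probability to the deterministic law $\rho$. Such a law is invariant under rerooting. Sequences may be indexed by a subsequence of the sizes.

The \emph{branch} of a dart $u$ of the tree is the part of the tree lying on the same side of its edge as $u$. Put $\partial_0u=\{u\}$ and $\partial_{r+1}u=\{abw,ab^2w:w\in\partial_ru\}$. The triangles of the darts of $\partial_{r-1}u$ form generation $r$ of the branch. Let $P^r_u$ be the ordered list of labels in the first $r$ generations, and set
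\[x^r_u=(P^r_u,P^r_{au}).\]
This is defined in finite configurations by lifting.

If $A$ carries an involution $c\mapsto\bar c$, a configuration is \emph{coherent} when $x_{au}=\overline{x_u}$ for all $u$. Its \emph{type} $\nu$ is the law of $x_\Delta=(x_u,x_{bu},x_{b^2u})$ for uniform $u$, and $\nu_1$ is the law of $x_u$. Let $\cC(\nu)$ be the set of coherent configurations of type $\nu$. The configuration model is the uniform law on $\cC(\nu)$.

The labelling $x^r$ is always coherent, for the involution exchanging its coordinates. By induction on the depth,
\begin{equation}\label{eq:consistent}
\text{if $(a',x^r)$ is coherent, then $x^r$ is also the depth-$r$ labelling of $(a',x)$.}
\end{equation}

We will use the usual \emph{exploration argument}. Suppose that darts from boundedly many classes are matched uniformly, with prescribed numbers of edges between classes. In a bounded exploration, each new edge leads to an asymptotically independent uniform dart of the appropriate class. Exploring from two independent roots shows that convergence $\Rightarrow$ is preserved. The new limit depends only on the old one, classes included, and on the limiting edge frequencies.

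In particular, if $\nu_N\to\nu$, the configuration model on $\cC(\nu_N)$ converges to the Markov chain $\MC(\nu)$. Under this law the root triangle has labels of law $\nu$, and each further triangle has law $\nu$ conditioned on the label forced by coherence.

\subsection{Entropy of configurations}

We write $H$ for Shannon entropy and $H_2$ for binary entropy. For a random configuration $X$ and a type $\nu$, set
\[h(X)=\frac{H(X)-\log(N-1)!!}N,\qquad F(\nu)=\frac13H(\nu)-\frac12H(\nu_1).\]
For a coherent invariant random labelling $z$ of the tree, $F(z)$ means $F$ of the law of $z_\Delta$.

If $\cC(\nu)$ is nonempty, there are $e^{NH(\nu)/3}N^{O(1)}$ labellings of type $\nu$. Each has $\prod_c\sqrt{(N\nu_1(c))!}\,N^{O(1)}$ coherent gluings. There are polynomially many types, so for every random coherent $X$,
\begin{equation}\label{eq:count}
|\cC(\nu)|=(N-1)!!\,e^{NF(\nu)+O(\log N)},\qquad h(X)\le\E F(\text{type of }X)+o(1).
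\end{equation}

Let $\rho$ be a limit of configurations. Put $F_r(\rho)=F(x^r)$, where $x$ has law $\rho$, and $F_\infty(\rho)=\inf_rF_r(\rho)$. By \eqref{eq:consistent}, the class $\cC$ of the type of $x^r$ can be seen as a set of configurations on the original alphabet, and it decreases with $r$. Thus $F_r$ is nonincreasing in $r$. As an infimum of continuous functions, $F_\infty$ is upper semicontinuous.

\begin{lem}\label{lem:basic}
Suppose that $X_N\Rightarrow\rho$.
\begin{enumerate}
\item We have $\limsup h(X_N)\le F_\infty(\rho)$.
\item Along the same sizes, there are sets $\mathcal Z_N$ of configurations whose empirical laws tend uniformly to $\rho$, and whose uniform elements satisfy $h\to F_\infty(\rho)$.
\item If $h(X_N)$ is bounded below, then $X_N$ is \emph{tree-like}: for each $r$, the number of dual cycles of length at most $r$ is $o(N)$ in probability.
\end{enumerate}
\end{lem}

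\begin{proof}
The first item follows from \eqref{eq:count}. For the second, take the class of the type of $x^{r_N}$ for a typical realisation of $X_N$, with $r_N\to\infty$ slowly.

In a uniform gluing, the expected number of sets of $k$ disjoint dual cycles of length at most $r$ is at most $C_r^k/k!$. So only a fraction $e^{-cN\log N}$ of configurations have $\eps N$ short cycles, where $c=c(\eps,r)>0$. If $X_N$ is one of them with probability $p$, then $h(X_N)\le O(1)-cp\log N$.
\end{proof}

It is essential that the constant in the next lemma does not depend on the alphabet.

\begin{lem}\label{lem:compare}
Let $X_N,X_N'$ be random coherent configurations whose types tend to $\nu$ in probability. Suppose that both satisfy $\liminf h\ge F(\nu)-\gamma$. Then, uniformly over isomorphism-invariant $\Lambda$-Lipschitz functions $\Phi$,
\[\E\big|\Phi(X_N)-\E\Phi(X'_N)\big|\le(8\sqrt\gamma+o(1))\Lambda N.\]
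\end{lem}

\begin{proof}
Let $\bar\Phi(\nu')$ be the mean of $\Phi$ on $\cC(\nu')$. All labellings of type $\nu'$ are isomorphic, so we may fix one and expose the edges in turn. Two outcomes of a step are coupled by a switching affecting at most four darts. Azuma's inequality gives $\log\E e^{s(\Phi-\bar\Phi)}\le4s^2\Lambda^2N$ for all real $s$.

Hence $\E|\Phi-\bar\Phi|\le4\Lambda\sqrt{N(D+\log2)}$ under any law with relative entropy $D$ from the uniform one. Apply this conditionally on the type. By \eqref{eq:count}, the mean of $D$ is at most $(\gamma+o(1))N$.

Finally, two types at distance $o(1)$ have labellings differing at $o(N)$ darts. Uniform matchings of sets differing in $k$ elements can be coupled to differ in $O(k)$ edges. So the two values of $\bar\Phi$ differ by $o(\Lambda N)$.
\end{proof}

\subsection{Enumeration and local limit of high genus triangulations}

We use the following results.
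\begin{itemize}
\item[(a)] Uniformly in $0\le g\le\frac{n+1}2$, we have $\tau(n,g)=n^{2g}\exp\big(nf(\frac g{n+1})+o(n)\big)$, where $f$ is continuous on $[0,\frac12]$ \cite[Thm.~3]{BL} and concave \cite[Sec.~2.3]{BCL}.
\item[(b)] The map $\bT$ converges locally in law to a PSHT $\TT$, which is a one-ended triangulation of the plane with finite degrees \cite[Thm.~1]{BL}.
\item[(c)] A random triangulation $T$ of the plane is \emph{weakly Markovian} if, for finite planar $t$ with one hole, $\P(t\subset T)$ depends only on the perimeter and the number of vertices of $t$. Such a $T$ is a mixture of PSHT \cite[Thm.~2]{BL}. The parameter of a PSHT is almost surely a function of the map \cite[Sec.~1.3]{BL}.
\end{itemize}

\begin{lem}\label{lem:quenched}
The conditional law $\mu_n$ of $\bT$ rerooted at a uniform dart, given $\bT$, converges in probability to the law of $\TT$.
\end{lem}

\begin{proof}
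Work with dual balls, and let $\mu$ be a subsequential limit in law of $\mu_n$. Let $\chi\ge0$ be continuous with $\E\chi(\mu)=1$. The law of $\bT$ weighted by $\chi(\mu_n)$ converges to $\E[\chi(\mu)\mu]$.

If $t,t'$ have the same perimeter and number of vertices, substituting $t'$ for $t$ is a bijection from $\{t\subset\bT\}$ to $\{t'\subset\bT\}$. It changes $\mu_n$ by $o(1)$. So $\E[\chi(\mu)\mu]$ is weakly Markovian. It is also absolutely continuous with respect to the law of $\TT$, hence equal to it by (c). Since $\chi$ is arbitrary, $\mu$ is the law of $\TT$ almost surely.
\end{proof}

\section{Cutting along a spanning tree}\label{sec:cut}

\subsection{The encoding}

Put independent uniform bits $\omega$ on the darts of $\TT$ and of $\bT$. A rooted spanning tree of a triangulation defines labels $\ell$ as follows: the dart from a vertex to its parent gets $\uparrow$, its reverse gets $\downarrow$, and all other darts get $0$. A spanning forest with one-ended components defines labels in the same way, the parent being in the direction of the end. In such a forest each vertex has finitely many descendants.

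\begin{lem}\label{lem:tree}
One can choose a rooted spanning tree as a function of $(\bT,\omega)$, and a spanning forest with one-ended components as a measurable root-independent function of $(\TT,\omega)$, so that the empirical law of $(\bT,\omega,\ell)$ converges locally in probability to the law of $(\TT,\omega,\ell)$.
\end{lem}

\begin{proof}
Almost surely $(\TT,\omega)$ has no nontrivial automorphism. Its law biased by the inverse degree of the root vertex is unimodular. It therefore defines a locally finite measure-preserving Borel graph with one-ended components. By \cite{CGMT}, a locally finite measure-preserving graph on a standard probability space, almost all of whose components are infinite and not two-ended, has an almost everywhere defined Borel spanning subforest with one-ended components. This gives $\ell$ on $\TT$.

Approximate this measurable rule by rules of finite radius, and apply them to $(\bT,\omega)$ with a slowly growing radius. By Lemma~\ref{lem:quenched}, the labels obtained have the required limit. Keep the pointer of a vertex if it has exactly one outgoing $\uparrow$ and lies on no cycle of such pointers. A vertex on a cycle has descending walks of every length, which does not happen in the limit. So we obtain a forest with $o(n)$ components.

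Complete it to a rooted spanning tree by adding $o(n)$ edges. A forest edge changes orientation only if its tree of descendants contains the new root or an endpoint of an added edge. For each $k$, this concerns $o(n)$ edges with at most $k$ descendants. The proportion of edges with more than $k$ descendants is small when $k$ is large. So only $o(n)$ labels change.
\end{proof}

Let $v=n+2-2g_n$ be the number of vertices. Cut $\bT$ along the tree, and match the $2v-2$ free darts uniformly at random. With the labels $y=(\omega,\ell)$, this gives a configuration $Y_N$. By the exploration argument, $Y_N\Rightarrow\rho_0$ for some law $\rho_0$.

We now define the decoding. Given any configuration $(a,y)$, first cut every edge that has a dart with $\ell\neq0$. For a free dart $u$ labelled $\uparrow$, set $u_0=u$ and $u_{i+1}=ab^{-1}u_i$, until $w=b^{-1}u_k$ is free. If $w$ is labelled $\downarrow$, gluing $u$ to $w$ is a \emph{fold of length $k$}. It \emph{closes} the vertex $\{u_0,\dots,u_k\}$. Different darts $u$ give different darts $w$, so folds can be performed simultaneously. Let $\Fold_R(a,y)$ be the partial gluing obtained after $R$ rounds, each performing all available folds of length at most $R$. This rule has bounded range, so it is $C_R$-Lipschitz.

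In $Y_N$, every fold restores an edge of $\bT$, because the only dart labelled $\downarrow$ that ends at the origin of $u$ is the reverse of $u$. The edge above a vertex can be folded once the edges to its children are restored. So $Y_N$ determines $(\bT,\omega)$, and by Lemma~\ref{lem:tree}, with high probability,
\begin{equation}\label{eq:fold}
d(\Fold_R(Y_N),\bT)\le\eps_RN,\qquad\text{where }\eps_R\to0\text{ as }R\to\infty.
\end{equation}
In particular $Y_N$ is uniform on a set $\mathcal Y_N$, and
\begin{equation}\label{eq:Y}
|\mathcal Y_N|=2^N(2v-3)!!\,(2n)!\,9^n\,n^{2g_n}e^{nf(\theta)+o(n)}.
\end{equation}

\subsection{The encoding has maximal entropy}

\begin{prop}\label{prop:maximal}
We have $h(Y_N)\to F_\infty(\rho_0)>-\infty$.
\end{prop}

\begin{proof}
Both $|\mathcal Y_N|$ and $(N-1)!!$ equal $n^{3n}e^{O(n)}$. So $h(Y_N)$ is bounded, $Y_N$ is tree-like, and $F_\infty(\rho_0)\ge\limsup h(Y_N)$.

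Take the sets $\mathcal Z_N$ of Lemma~\ref{lem:basic} for $\rho_0$. After discarding a fraction $o(1)$, their elements are uniformly tree-like. We must show that $|\mathcal Z_N|\le|\mathcal Y_N|e^{o(n)}$. The difficulty is that $o(n)$ defects could contribute a factor $n^{o(n)}$, so the powers of $n$ must be followed exactly.

Apply $\Fold_{R_N}$ to $Z\in\mathcal Z_N$, with $R_N\to\infty$ slowly. Suppose that $j$ edges are cut, $j_1$ folds are performed, and $2j_2=2(j-j_1)$ darts remain free. At a polynomial cost, we may assume that these numbers are constant on $\mathcal Z_N$. Glue the remaining darts in any of the $(2j_2-1)!!$ ways. This gives a gluing $T'$ with $c$ components, $v'$ vertices and total genus $g'$. By Euler's formula, $2g'=n+2c-v'$.

For fixed $R$, the labelled partial gluings $\Fold_R(Z)$ and $\Fold_R(Y_N)$ have the same asymptotic local statistics. By \eqref{eq:fold}, $j_2=o(n)$ and $(T',y)$ converges locally to $(\TT,\omega,\ell)$, uniformly in all choices. Consequently
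\[c=o(n),\qquad v'=v+o(n),\qquad j=v+o(n),\qquad g'=g_n+o(n).\]
Moreover, $\ell$ and the set of cut darts agree, outside $o(n)$ darts, with fixed functions of $(T',\omega)$. So at most $2^N(2j-1)!!\,e^{o(n)}$ configurations $Z$ lead to a given $T'$.

We claim that
\begin{equation}\label{eq:euler}
v'\ge j_1+c.
\end{equation}
When a fold closes a vertex, all darts of that vertex except $u$ are already glued. So distinct folds close distinct vertices. For the same reason, the vertex containing the dart $w$ of a fold can only be closed by a strictly later fold. Taking a last fold in each component, if there is one, shows that each component has a vertex closed by no fold. This proves \eqref{eq:euler}.

The number of gluings with $c$ components and total genus $g'$ is
\[\frac{(2n)!\,9^n}{c!}\sum_{\substack{m_1+\dots+m_c=n\\k_1+\dots+k_c=g'}}\ \prod_i\frac{\tau(m_i,k_i)}{6m_i}.\]
The sum has $e^{o(n)}$ terms. By (a), for every $\eps>0$ and all $m\le n$,
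\[\tau(m,k)\le n^{2k}\exp\big((m+1)f(\tfrac k{m+1})+\eps m+C_\eps\big).\]
By concavity of $f$, each product is then at most $n^{2g'}e^{nf(\theta)+o(n)}$.

Stirling's formula gives $c!=n^ce^{o(n)}$, $(2j_2-1)!!=n^{j_2}e^{o(n)}$ and $(2j-1)!!=(2v-3)!!\,n^{j-v}e^{o(n)}$. Counting the pairs $(Z,T')$ and dividing by \eqref{eq:Y}, we get
\[\frac{|\mathcal Z_N|}{|\mathcal Y_N|}\le e^{o(n)}\sum_{c,v'}n^{2g'-2g_n-c+j-v-j_2}=e^{o(n)}\sum_{c,v'}n^{c+j_1-v'-2},\]
where the sums run over the values that occur. By \eqref{eq:euler}, this is at most $e^{o(n)}$.
\end{proof}

\section{Rewiring into a Markov chain}\label{sec:rewire}

\begin{prop}\label{prop:rewire}
Let $(a,x)\Rightarrow\rho$ be random coherent configurations with $h(a,x)$ bounded below. Let $\nu$ be the limiting type and $\gamma(\rho)=F(\nu)-F_\infty(\rho)$. Along a subsequence, there are random gluings $a'$ such that $(a',x)$ is coherent and
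\[(a',x)\Rightarrow\MC(\nu),\qquad h(a',x)\ge h(a,x)-o(1),\qquad\E\,d(a,a')\le\big(5\sqrt{\gamma(\rho)}+o(1)\big)N.\]
\end{prop}

\begin{proof}
Suppose first that $\gamma=\gamma(\rho)>0$. We construct one improving step.

\emph{Dependence across an edge.} Under $\rho$, let $J_L$ be the conditional mutual information $I(P^L_u;P^L_{au}\mid x_u)$. We have
\[F_L(\rho)-F(\nu)=\tfrac13H(P^L_{au},P^L_{abu},P^L_{ab^2u}\mid x_\Delta)-\tfrac12H(P^L_u,P^L_{au}\mid x_u).\]
The first entropy is at least $3H(P^L_{au}\mid P^{L+1}_u)\ge3H(P^L_{au}\mid x_u)-3J_{L+1}$. The second is at most $2H(P^L_{au}\mid x_u)$. Hence $\sup_LJ_L\ge\gamma$.

Select each edge independently with probability $\delta$. Let $M$ be the set of selected edges and $K$ the set of the others. The \emph{profile} $\xi_u$ of a dart of $M$ is the part of $P^L_u$ reached without crossing $M$. It is a function of $(K,x)$. The empirical law $\kappa_N$ of $(\xi_u,\xi_{au})$ over the darts of $M$ converges to some law $\kappa$. For $L$ large and then $\delta$ small, we have
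\[J:=I_\kappa(\xi_u;\xi_{au}\mid x_u)\ge\gamma/2.\]
Let $\kappa^*$ be the law with the same marginals under which the two profiles are independent given $x_u$. Then $J=H(\kappa^*)-H(\kappa)$, which is also the relative entropy of $\kappa$ with respect to $\kappa^*$.

\emph{The step.} Let $\kappa_N^*$ be the most frequent empirical law among all coherent matchings of the darts of $M$. Counting as in \eqref{eq:count} shows that $\kappa^*_N\to\kappa^*$, and that it is more frequent than $\kappa_N$ by a factor $e^{\delta NJ/2+o(N)}$.

For each pair of profiles that is more common in $\kappa_N$ than in $\kappa^*_N$, delete the excess edges uniformly from $M$. Rematch the freed darts uniformly among the ways that produce $\kappa^*_N$. Call the result $M'$, and let $a'=K\cup M'$. By Pinsker's inequality,
\begin{equation}\label{eq:cost}
\E\,d(a,a')\le\big(\delta\sqrt{J/2}+o(1)\big)N.
\end{equation}

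Profile-preserving permutations commute with this operation and act transitively on the matchings with a given empirical law. So the operation sends the uniform law on one such set to the uniform law on the other. Relative entropy cannot increase under a Markov kernel. Conditioning on $(K,x,\kappa_N)$, we obtain
\[H(K,M',x)\ge H(K,M,x)+\delta NJ/2-o(N).\]
Also $H(K,M,x)=H(a,x)+\frac N2H_2(\delta)$, while $H(K,M',x)\le H(a',x)+\frac N2H_2(\delta)$. Therefore $h(a',x)\ge h(a,x)+\delta J/2-o(1)$.

By the exploration argument, $(a',x)\Rightarrow\rho'$, where $\rho'$ depends only on $\rho,L,\delta$. Apply the same step to a uniform element of the set $\mathcal Z_N$ of Lemma~\ref{lem:basic}. This gives $F_\infty(\rho')\ge F_\infty(\rho)+\delta J/2$, and so
\begin{equation}\label{eq:gain}
\sqrt{\gamma(\rho)}-\sqrt{\gamma(\rho')}\ge\frac{\delta J}{4\sqrt\gamma}\ge\frac14\delta\sqrt{J/2}.
\end{equation}

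\emph{Conclusion.} Consider the pairs $(\rho',D)$ for which, along some subsequence, there are coherent $(a',x)\Rightarrow\rho'$ with $h(a',x)\ge h(a,x)-o(1)$ and $\E\,d(a,a')\le(D+o(1))N$. This set contains $(\rho,0)$ and is closed, by diagonal extraction. The lower semicontinuous function $D+5\sqrt{\gamma(\rho')}$ attains its minimum on it.

At a minimiser, $D\le5\sqrt{\gamma(\rho)}$. Also $\gamma(\rho')=0$, since otherwise a further step would lower the function, by \eqref{eq:cost} and \eqref{eq:gain}. Now compare $\mathcal Z_N$ for $\rho'$ with the configuration model of the same type, using Lemma~\ref{lem:compare} with $\Phi$ the number of occurrences of a local pattern. This gives $\rho'=\MC(\nu)$.
\end{proof}

\section{Entropy after erasing labels}\label{sec:max}

Fix a map from $A$ to another finite alphabet, and write $y$ for the image of a labelling $x$. The point of the next result is that it compares different sizes.

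\begin{prop}\label{prop:erase}
Let $(\hat a,\hat x)$ be uniform in $\cC(\nu_N)$, where $\nu_N\to\nu$. Along any other sequence of sizes, let $(a,x)\Rightarrow\MC(\nu)$ with $h(a,x)$ bounded below. Then
\[\liminf h(\hat a,\hat y)\ge\limsup h(a,y).\]
\end{prop}

We compare both sides with the same function of a fixed point of Bayes' rule on the tree.

\subsection{Channels}

Let $x$ have law $\MC(\nu)$, and ignore letters with $\nu_1(c)=0$. A \emph{signal} at a dart $u$ is a random variable generated from $x_u$ by a probability kernel. Signals at different darts are generated independently. The \emph{channel} of a signal is the law of the posterior distribution of $x_u$ given the signal. Channels are exactly the laws on the simplex with barycentre $\nu_1$.

Write $\pi\preceq\pi'$ if $\int g\,d\pi\ge\int g\,d\pi'$ for all continuous concave $g$. By Blackwell's theorem \cite{Bl}, this holds if and only if a signal with channel $\pi$ can be simulated from one with channel $\pi'$.

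Fix $s,\eta\in(0,1)$. Independently, each triangle is \emph{pinned} with probability $s$ and \emph{extra-pinned} with probability $\eta$. Its \emph{observation} $o_\Delta$ consists of $y_\Delta$, together with $x_\Delta$ if it is pinned. Let $o'_\Delta$ consist of $o_\Delta$, the indicator of being extra-pinned, and $x_\Delta$ in that case.

Let $\sB\pi$ be the channel at $u$ of the observation of its triangle together with $\pi$-signals at $\partial_1u$. Let $\sP\pi$ be the channel which reveals $x_u$ with probability $\eta$ and gives a $\pi$-signal otherwise. Both operators are monotone and weakly continuous. Using $o'$ instead of $o$ replaces $\sB$ by $\sP\sB$. The \emph{$L$-posterior} is the posterior of $x_u$ given the observations in the first $L$ generations of its branch and signals at $\partial_Lu$. For $\pi$-signals it has law $\sB^L\pi$.

Let $V(\pi)$ be the conditional entropy of $x_\Delta$ given $o_\Delta$ and $\pi$-signals at the three darts glued to $\Delta$. Define $V'(\pi)$ likewise with $o'_\Delta$. Let $U(\pi)$ be the conditional entropy of $x_u$ given $\pi$-signals at $u$ and $au$. All three are nonincreasing in $\pi$. Put
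\[\mathcal B(\pi)=F(\nu)-\tfrac13V(\pi)+\tfrac12U(\pi).\]

\begin{lem}\label{lem:quant}
For every channel $\pi$ there is a finite-valued measurable map $q$ on the simplex such that $\pi\preceq\sP(q\pi)$. Here $q\pi$ is the channel of the image under $q$ of the posterior.
\end{lem}

\begin{proof}
Subtracting an affine function, it suffices to consider concave $g$ vanishing at the vertices of the simplex. Then $g\ge0$, and $g(m)\ge cg(m')$ whenever $m\ge cm'$ coordinatewise.

Split each open face charged by $\pi$ into a remainder of measure at most $\delta$ and finitely many cells, in each of which all pairs satisfy $m\ge(1-\eta/2)m'$. Let $q$ record the part. The channel $q\pi$ moves the mass of each part to its barycentre. The cells contribute at most $(1-\eta/2)^{-1}\int g\,d\pi$ to $\int g\,d(q\pi)$.

For $m,m'$ in the same open face, $g(m)$ is at least $g(m')$ times the smallest positive coordinate of $m$. Integrating in $m$ gives $g(m')\le C_\pi\int g\,d\pi$. So the remainders contribute at most $2^{|A|}C_\pi\delta\int g\,d\pi$. For small $\delta$ we get $(1-\eta)\int g\,d(q\pi)\le\int g\,d\pi$, as required.
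\end{proof}

We also need an identity. Let $Q_u$ be a finite-valued function, the same for all $u$, of the labels and pins of both kinds in the branch of $u$. Put $z_u=(Q_u,Q_{au})$. Let $Q^{\rm out}$ list the values of $Q$ at the darts of $\Delta$, and $Q^{\rm in}$ its values at their partners. The Markov property gives $H(z_u\mid x_u)=2H(Q_u\mid x_u)$ and $H(Q^{\rm in}\mid x_\Delta)=3H(Q_u\mid x_u)$. Hence
\begin{equation}\label{eq:causal}
F(x,z)=F(\nu)+\tfrac13H(Q^{\rm out}\mid Q^{\rm in},x_\Delta).
\end{equation}

\subsection{Upper bound}

The \emph{$L$-experiment} with channel $\pi$ consists of the labels and pins in the dual ball of radius $L$ around $\Delta$, of $\pi$-signals at the outside darts glued to the ball, and of the posterior of the labels in the ball given the observations and signals. Let $\mu_L$ be the resulting posterior of $x_\Delta$. Let $\mathcal G_L$ be the $\sigma$-field of the labels and pins in the ball.

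\begin{lem}\label{lem:upper}
Suppose that $\pi=\sB\pi$, $\pi'=\sP\sB\pi'$ and $\pi\preceq\pi'$. Put $D=V(\pi)-V'(\pi')\ge0$. Then
\begin{equation}\label{eq:local}
\limsup_{L\to\infty}\E\big\|\mu_L-\E[\mu_L\mid\mathcal G_L]\big\|_2^2\le2D.
\end{equation}
Moreover, every tree-like sequence $(a,x)\Rightarrow\MC(\nu)$ satisfies
\begin{equation}\label{eq:upper}
\limsup h(a,y)\le\mathcal B(\pi)+\tfrac13\big(D+H_2(s)+H_2(\eta)\big).
\end{equation}
\end{lem}

\begin{proof}
\emph{A stable fixed point.} Since $\sB\pi'\preceq\pi'$, the channels $\sB^L\pi'$ decrease to a channel $\pi^+$. It satisfies
\[\sB\pi^+=\pi^+,\qquad\pi\preceq\pi^+\preceq\sP\pi^+\preceq\sP\sB\pi'=\pi'.\]
Put $\delta_L^2=\int\|m\|_2^2\,d(\sB^L\pi')-\int\|m\|_2^2\,d\pi^+$, which tends to $0$. Orthogonality of conditional expectations gives the following property.

\smallskip
$(*)$ If the signals at $\partial_Lu$ are replaced by functions of themselves, and both channels lie between $\pi^+$ and $\pi'$, then the $L$-posterior moves by at most $\delta_L$ in $L^2$.
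\smallskip

\emph{The posterior forgets the randomness of the signals.} Take two conditionally independent families of $\pi^+$-signals at $\partial_Lu$. Give each of these darts an independent uniform time in $[0,1]$, at which it switches from the first family to the second. Consider the signal that records this time and the values in use at times $i\eta$ and $(i+1)\eta$. Its channel lies between $\pi^+$ and $\sP\pi^+$. By $(*)$, the $L$-posteriors at these two times differ by at most $2\delta_L$.

So the two families give $L$-posteriors within $2\lceil1/\eta\rceil\delta_L$ of each other. The $L$-posterior is therefore just as close to its conditional expectation given the labels and pins of the first $L$ generations. These conditional expectations form a martingale, because $\sB\pi^+=\pi^+$. Let $m_u$ be its limit.

Then $m_u$ is a function of the labels and pins in the branch of $u$, and it is the limit in probability of the $L$-posteriors. It follows that $m_u$ has law $\pi^+$ and is the posterior of $x_u$ given $m_u$. It is also obtained by Bayes' rule from $m_{abu}$, $m_{ab^2u}$ and the observation at $u$, since this rule is continuous wherever its denominator is positive.

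In the $L$-experiment, simulate the $\pi$-signals from $\pi^+$-signals. Let $\mu_L^+$ be the posterior of $x_\Delta$ given the latter. By Pinsker's inequality, $\E\|\mu_L^+-\mu_L\|_2^2\le2(V(\pi)-V(\pi^+))\le2D$. By the above, $\mu^+_L$ is within $o(1)$ of a $\mathcal G_L$-measurable variable. This proves \eqref{eq:local}.

\emph{A finite description of the posteriors.} Take $q$ from Lemma~\ref{lem:quant} for $\pi^+$. At $w\in\partial_Lu$, consider the signal made of $m_w$, together with $x_w$ if the triangle of $w$ is extra-pinned. Its channel is $\sP\pi^+$. We may coarsen it by forgetting the extra pin, or by replacing $m_w$ with $q(m_w)$. In both cases the channel stays above $\pi^+$. By $(*)$, $m_u$ is within $2\delta_L$ of a function of the observations $o'$ in its branch and of $(q(m_w))_{w\in\partial_Lu}$.

Let $Q_u=Q^L_u$ list $q(m_w)$ and the observation $o'$ at $w$, for all $w\in\partial_0u\cup\dots\cup\partial_{L-1}u$. We have just shown that $m_u$ is measurable with respect to $o'_\Delta$ and $(Q^L_{abu},Q^L_{ab^2u})_{L\ge1}$. Since $q$ is fixed and finite-valued,
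\[e_L:=H(Q^{\rm out}\mid Q^{\rm in},o'_\Delta)\to0.\]

\emph{Counting.} Put $z_u=(Q_u,Q_{au})$. By \eqref{eq:causal},
\[F(z)=F(\nu)+\tfrac13H(Q^{\rm out}\mid Q^{\rm in},x_\Delta)-\tfrac13H(x_\Delta\mid z_\Delta)+\tfrac12H(x_u\mid z_u).\]
We bound the three entropies in turn.
\begin{itemize}
\item The first is at most $e_L+H_2(s)+H_2(\eta)$.
\item The list $Q_u$ is a function of the observations $o'$ in the first $L$ generations and of $(m_w)_{w\in\partial_Lu}$. So its channel is at most $(\sP\sB)^L\pi^+\preceq\pi'$, and the second entropy is at least $V'(\pi')-e_L$.
\item As $L\to\infty$, the limit of the third is at most $H(x_u\mid m_u,m_{au})=U(\pi^+)\le U(\pi)$.
\end{itemize}
Thus $\limsup_LF(z)$ is at most the right side of \eqref{eq:upper}.

For fixed $L$, approximate $q(m_u)$ in probability by a function of a finite part of the branch. This changes $F(z)$ arbitrarily little. Apply the resulting local rule to $(a,x)$ with independent pins. We get a coherent labelling $z$ which determines $y$, and whose type converges to the one on the tree. Since $h(a,y)\le h(a,z)$, the bound \eqref{eq:count} gives \eqref{eq:upper}.
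\end{proof}

\subsection{Lower bound}

In this subsection $(a,x)$ is uniform in $\cC(\nu_N)$. Hide each edge independently with probability $\beta=1/\log N$, and let $K$ be the partial gluing of visible edges. Let $\Delta_1,\Delta_2,\dots$ be independent uniform triangles. Set
\[O_p=\big(K,y,(\Delta_i,x_{\Delta_i})_{i\le p}\big),\qquad\alpha_p=H(x_{\Delta_{p+1}}\mid O_p,\Delta_{p+1}).\]
The sequence $\alpha_p$ is nonincreasing and lies in $[0,3\log|A|]$.

Fix $\eps\in(0,\frac12)$ and an integer $J$. For $1\le j\le J+1$, we can choose $p_j=\frac{j\eps N}{3J}+O(N^{2/3})$ such that $\alpha_{p_j}-\alpha_{p_j+\lceil\log N\rceil}\le N^{-1/2}$. Along a subsequence, there is a fixed $j\le J$ with
\begin{equation}\label{eq:gap}
\alpha_{p_j}-\alpha_{p_{j+1}}\le3\log|A|/J.
\end{equation}
Write $O=O_{p_j}$ and $O'=O_{p_{j+1}}$. Locally, $O$ pins triangles with probability $s=1-e^{-j\eps/J}$, and $O'$ adds extra pins with probability $\eta=1-e^{-\eps/J}$. Both are at most $\eps$.

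Take $k$ further uniform triangles, with $k$ fixed. By the chain rule, the expected relative entropy of the joint posterior of their labels, with respect to the product of its marginals, is at most $kN^{-1/2}$. This holds given $O$ and given $O'$. Therefore
\begin{equation}\label{eq:pin}
\text{the expected total variation distance between these two laws is }O(N^{-1/4}).
\end{equation}

Let $\pi_N$ be the empirical law of $\P(x_w=\cdot\mid O)$ over the free darts $w$ of $K$. Define $\pi_N'$ likewise from $O'$. Pass to a subsequence along which $(\pi_N,\pi'_N)$ converges in law to a random pair $(\pi,\pi')$.

\begin{lem}\label{lem:cavity}
Almost surely $\pi,\pi'$ are channels with $\pi=\sB\pi$, $\pi'=\sP\sB\pi'$ and $\pi\preceq\pi'$.

Moreover, take the balls of radius $L$ around $k$ independent uniform darts. Record their labels, their pins, and the joint posterior of their labels given $O$. Jointly with $\pi_N$, these data converge to those of $k$ conditionally independent $L$-experiments with channel $\pi$. The same holds for $O'$, with $\pi'$ and both kinds of pins.
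\end{lem}

\begin{proof}
By second moment estimates, with high probability $K$ has $(1+o(1))\beta N$ free darts, whose labels have empirical law $\nu_1+o(1)$. It also has $(1+o(1))\beta^3N/3$ isolated triangles, whose labels and pins have asymptotically the same empirical law as on the tree. The first fact shows that $\pi,\pi'$ have barycentre $\nu_1$.

With high probability the $k$ balls and their incident edges form disjoint trees, all these edges are visible, and their labels are in the support of $\nu_1$. Remove these edges from $K$ to get $K^-$, and define $O^-$ accordingly. Let $\mathbf v$ list one dart of each triangle of the balls, in a fixed order of exploration. Let $\mathbf w$ list the outside darts that were freed. Giving $K$ and the roots is equivalent to giving $(K^-,\mathbf v,\mathbf w)$.

The probability of $(K,x)$ is proportional to $(\frac{1-\beta}\beta)^{|K|}$ times the number of coherent matchings of the free darts. Adding an edge with label $c$ divides the latter number by $(1+o(1))\beta N\nu_1(c)$. So, up to $o(1)$ in total variation, the law of $(O^-,x,\mathbf v,\mathbf w)$ is obtained as follows.
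\begin{itemize}
\item Sample $(O^-,x)$ with the law of $(O,x)$.
\item Pick the entries of $\mathbf v$ uniformly among darts of isolated triangles, and those of $\mathbf w$ uniformly among free darts, all independently.
\item Weight by $W=\prod_{\{u,u'\}}\mathbf 1_{x_{u'}=\overline{x_u}}/\nu_1(x_u)$, the product being over the edges to be restored.
\end{itemize}
Here $W=0$ outside the support of $\nu_1$. Thus $W$ is bounded, and its mean over the picks tends to $1$.

The picks are made in $O^-$-measurable sets of size at least $N/(\log N)^4$. By \eqref{eq:pin}, before weighting, the picked labels are asymptotically independent given $O^-$. Those of $\mathbf w$ have posteriors sampled independently from $\pi_N(O^-)$. By symmetry, isolated triangles with the same observation have the same posterior. It equals the conditional mean of their empirical law, so it tends to $\nu$ conditioned on the observation.

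Weighting this product law by $W$ gives exactly the $k$ experiments on the tree. Closeness of joint laws in total variation implies closeness in mean of the posteriors given $(O^-,\mathbf v,\mathbf w)$. If we add one more uniform free dart, not involved in $W$, we see that its posteriors given $O^-$ and $O$ are close. So $\pi_N(O^-)-\pi_N(O)\to0$ weakly in probability. This proves the second assertion.

Repeat the computation with a uniform \emph{free} dart as the root, removing only the two other edges of its triangle. The limiting law of its posterior, given $\pi$, is then $\sB\pi$. By definition it is also $\pi$. Similarly $\pi'=\sP\sB\pi'$.

Finally, consider the empirical law over free darts of $(m,m',c)$, where $m,m'$ are the two posteriors and $c$ is the label. For continuous $g$, \eqref{eq:pin} with $k=2$ shows that the empirical means of $g(m)(\delta_c-m)$ and $g(m)(\delta_c-m')$ tend to $0$ in probability. So almost every limiting empirical law satisfies $\E[m'\mid m]=m$. This gives $\pi\preceq\pi'$.
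\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:erase}]
Start from a subsequence realising the lower limit, and keep the notation of this subsection. By Lemma~\ref{lem:cavity}, Lemma~\ref{lem:upper} applies to almost every $(\pi,\pi')$. Also $\alpha_{p_j}\to\E V(\pi)$ and $\alpha_{p_{j+1}}\to\E V'(\pi')$. So \eqref{eq:gap} gives $\E D\le3\log|A|/J$.

Let $S$ be the set of triangles pinned in $O$. Sample $x'$ from the posterior of $x$ given $O$, independently of $(a,x)$ given $O$. Then
\[H(x\mid O)=H(x'\mid O,a,x)\le H(x'\mid a,x,S).\]
Let $z$ be the depth-$L$ labelling of labels and pins. The pair $(a,z)$ is equivalent to $(a,x,S)$. So $h(a,z)\to F(\nu)+\frac13H_2(s)$, which by \eqref{eq:causal} is the value of $F(z)$ on the tree.

Apply \eqref{eq:count} to the coherent labelling $(z_u,x'_u,x'_{au})$. We have $x'_{au}=\overline{x'_u}$ except on the $o(N)$ hidden edges. By Lemma~\ref{lem:cavity} with $k=1,2$, the type of this labelling converges in law to its law in the $L$-experiment given $\pi$, with $x'$ drawn from the posterior. Subtracting $h(a,z)$, we get
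\[\limsup\frac{H(x\mid O)}N\le\E\Big[\tfrac13H_\pi(x'_\Delta\mid z_\Delta)-\tfrac12H_\pi(x'_u\mid z_u)\Big],\]
where $H_\pi$ denotes entropy in that experiment.

Conditioning further on all labels, pins and signals gives $H_\pi(x'_u\mid z_u)\ge U(\pi)$. The first entropy is the mean entropy of $\E[\mu_L\mid\mathcal G_L]$, whereas $V(\pi)$ is the mean entropy of $\mu_L$. Let $L\to\infty$, and use \eqref{eq:local} with the uniform continuity of entropy on the simplex. We obtain
\[\limsup\frac{H(x\mid O)}N\le\E\big[\tfrac13V(\pi)-\tfrac12U(\pi)\big]+\zeta_J,\]
where $\zeta_J$ depends only on $J$ and $A$, and tends to $0$ as $J\to\infty$.

Since $H(x\mid a,y)\le H(x\mid K,y)\le H(x\mid O)+(\eps+o(1))N\log|A|$ and $h(a,x)\to F(\nu)$, the configuration model satisfies
\[\liminf h(a,y)\ge\E\mathcal B(\pi)-\zeta_J-\eps\log|A|.\]
By \eqref{eq:upper}, the upper limit for the other sequence is at most $\E\mathcal B(\pi)+\log|A|/J+H_2(\eps)$. Subtract, and let $J\to\infty$ and $\eps\to0$.
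\end{proof}

\section{Free energies and isoperimetry}\label{sec:proofs}

\subsection{Sequences of maximal entropy}

\begin{prop}\label{prop:general}
For all large $N\in6\mathbb N$, let $Y_N=(a,y)$ be uniform on a set of configurations. Suppose that $Y_N\Rightarrow\rho_0$ and $h(Y_N)\to F_\infty(\rho_0)>-\infty$. Fix $r_0$, a finite set $\Sigma$ and a Lipschitz function $\psi$ on types, and put
\[\Phi(a,y)=\log\sum_{\sigma\in\Sigma^{[N]}}\exp\big(N\psi(\text{type of }(y,\sigma)^{r_0})\big).\]
Then $\Phi(Y_N)/N$ converges in probability to a constant.
\end{prop}

\begin{proof}
The function $\Phi$ is $O(N)$, and it is $\Lambda$-Lipschitz for some $\Lambda=\Lambda(\psi,r_0)$. Lemma~\ref{lem:compare}, applied to $(a,y^r)$ with $r$ large, gives $\E|\Phi(Y_N)-\E\Phi(Y_N)|=o(N)$. Let $\phi=\limsup\E\Phi(Y_N)/N$. It suffices to show that the lower limit is at least $\phi$.

Work along a subsequence realising $\phi$. Discard a fraction $o(1)$ of the configurations, so that $\Phi/N\to\phi$ and the empirical laws tend to $\rho_0$ uniformly. Sort the triples $(a,y,\sigma)$ by the type of $(y,\sigma)^{r_N}$, where $r_N\to\infty$ so slowly that there are $e^{o(N)}$ types. Let $X_N$ be uniform in the group of largest total weight. Along a further subsequence $X_N\Rightarrow\rho$, where $\rho$ has marginal $\rho_0$. Writing $\psi(\rho)$ for the limiting value of $\psi$, we have
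\begin{equation}\label{eq:gibbs}
F_\infty(\rho)\ge\liminf h(X_N)\ge F_\infty(\rho_0)+\phi-\psi(\rho).
\end{equation}

Fix $\gamma>0$. Choose $r\ge r_0$ such that $F_r-F_\infty\le\gamma$ at both $\rho$ and $\rho_0$. Let $x=(y,\sigma)^r$, with limiting type $\nu$. The labelling $x^L$ is equivalent to $(y,\sigma)^{r+L}$, so passing to $x$ does not change $F_\infty$. Proposition~\ref{prop:rewire} gives $(a',x)\Rightarrow\MC(\nu)$, at expected distance at most $(5\sqrt\gamma+o(1))N$ from $(a,x)$.

By \eqref{eq:consistent}, the weight of $\sigma$ is the same for $a'$ as for $a$. So the Gibbs variational inequality gives
\[\tfrac1NH(\sigma\mid a',y)\le\tfrac1N\E\Phi(a',y)-\psi(\rho)+o(1)\le\phi-\psi(\rho)+5\Lambda\sqrt\gamma+o(1).\]
Rewiring lost only $o(N)$ entropy. With \eqref{eq:gibbs}, this yields
\[\liminf h(a',y)\ge F_\infty(\rho_0)-5\Lambda\sqrt\gamma.\]

We now pass to all sizes. For each large $N$, take disjoint copies of a realisation of $X_{N'}$, where $N'\to\infty$ and $N'=o(N)$. Fill the remaining $o(N)$ darts arbitrarily. The depth-$r$ labelling has a type $\nu_N\to\nu$. Let $(\hat a,\hat y,\hat\sigma)$ correspond to a uniform element of $\cC(\nu_N)$. By Proposition~\ref{prop:erase},
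\[\liminf h(\hat a,\hat y)\ge F_r(\rho_0)-\gamma-5\Lambda\sqrt\gamma.\]
The labellings $\hat y^r$ and $y^r$ have the same limiting type. Lemma~\ref{lem:compare} therefore gives
\[|\E\Phi(Y_N)-\E\Phi(\hat a,\hat y)|\le\Big(8\sqrt{\gamma+5\Lambda\sqrt\gamma}+o(1)\Big)\Lambda N.\]
On the other hand, by the Gibbs inequality, \eqref{eq:count} and \eqref{eq:gibbs},
\begin{align*}
\tfrac1N\E\Phi(\hat a,\hat y)&\ge\psi(\rho)+h(\hat a,\hat y,\hat\sigma)-h(\hat a,\hat y)-o(1)\\
&\ge\psi(\rho)+F_r(\rho)-F_r(\rho_0)-o(1)\ \ge\ \phi-\gamma-o(1).
\end{align*}
Since $\Lambda$ does not depend on $\gamma$, letting $\gamma\to0$ finishes the proof.
\end{proof}

\subsection{Back to triangulations}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By uniform approximation, we may assume that $\psi$ is Lipschitz. Let $Y_N$ be the encoding of Section~\ref{sec:cut}, and fix $R$. Wherever the dual graph of $Y_N$ is a tree up to a large enough radius, the coloured ball of radius $r$ in $\Fold_R(Y_N)$ is a function of $(y,\sigma)^{r_0}$, for some $r_0=r_0(r,R)$. We give this function an arbitrary value if the ball has a free dart.

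By \eqref{eq:fold} and tree-likeness, $L_r(\bT,\sigma)$ is within $C_r\eps_R+o(1)$ of a fixed linear function of the type of $(y,\sigma)^{r_0}$. This holds with high probability, uniformly in $\sigma$. By Propositions~\ref{prop:maximal} and~\ref{prop:general}, the quantity in the theorem is thus within $O(\eps_R)+o(1)$ of a sequence converging in probability to a constant. Now let $R\to\infty$.

Two sequences $(g_n)$ with the same $\theta$ give the same limit, as one sees by alternating between them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lg}]
Apply Theorem~\ref{thm:free} to $\lambda\psi$ and divide by $\lambda>0$. The result is within $\log|\Sigma|/\lambda$ of $\max_\sigma\psi(L_r(\bT,\sigma))$. So this maximum converges in probability to a constant for every continuous $\psi$.

In particular, the distance from each point of $\mathcal P_{r,\Sigma}$ to our random set converges. These distance functions are $1$-Lipschitz on a compact space, so they converge uniformly. This is Hausdorff convergence.
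\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Take $\Sigma=\{0,1\}$, and let $S$ be the set of faces whose three darts have colour $1$. The quantity $\big(|\partial S|+3\big||S|-2\alpha n\big|\big)/(2n)$ is a continuous function of $L_1(\bT,\sigma)$. Adding or removing a face changes $|\partial S|$ by at most $3$, so its minimum is $I_n(\alpha)+O(1/n)$. Hence $I_n(\alpha)$ converges. The same observation shows that $I_n$ is $3$-Lipschitz up to $O(1/n)$, so the convergence is uniform.

By \cite[Thm.~1]{LL}, for each $\eps>0$ there is $\kappa>0$ such that, with probability at least $1-\eps$, the dual of $\bT$ contains a subgraph with at least $(1-\eps)3n$ edges and Cheeger constant at least $\kappa$. Such a subgraph contains at least $(1-\eps)2n$ faces. On this event $I_n(\alpha)\ge\kappa(\min(\alpha,1-\alpha)-\eps)-o(1)$. Since the limit is deterministic, it is positive on $(0,1)$.
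\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
Extend $G_n$ to a $1$-Lipschitz function on isomorphism classes of partial gluings. Let $X_n$ be the configuration model for the type of $y^r$ in a typical realisation of $Y_N$. Apply Lemma~\ref{lem:compare} to $G_n\circ\Fold_R$. With Proposition~\ref{prop:maximal} and \eqref{eq:fold}, it gives
\[\E\big|G_n(\bT)-\E G_n(\Fold_R(X_n))\big|\le\Big(\eps_R+8C_R\sqrt{F_r(\rho_0)-F_\infty(\rho_0)}+o(1)\Big)N,\]
uniformly in $G_n$. Taking $R$ and then $r$ large proves the concentration. The coupling follows by Kantorovich duality.
\end{proof}

\begin{corr}\label{cor:vertex}
Let $w:\Sigma^2\to(0,\infty)$ be symmetric. Let $Z_n$ be the sum, over $\Sigma$-colourings $\sigma$ of the vertices of $\bT$, of the product over edges $\{p,p'\}$ of $w(\sigma_p,\sigma_{p'})$. Then $\frac1n\log Z_n$ converges in probability to a constant. So does the maximum cut divided by $n$.
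\end{corr}

\begin{proof}
Colour darts instead, with weight $w(\sigma_u,\sigma_{au})$ per edge and a penalty $e^{-\lambda}$ for each dart such that $\sigma_u\ne\sigma_{bau}$. Theorem~\ref{thm:free} applies to this partition function $Z_{n,\lambda}$, and $Z_{n,\lambda}\ge Z_n$.

Let $N_D$ count the darts at vertices of degree larger than $D$. A colouring with $k$ penalised darts becomes constant around each vertex after changing at most $Dk+N_D$ colours. Given the penalised darts, this operation is at most $|\Sigma|^k$-to-one. So, for some $C=C(w)$,
\[Z_{n,\lambda}\le Z_n\,e^{CN_D}\big(1+|\Sigma|e^{CD-\lambda}\big)^N.\]
Let $n$, then $\lambda$, then $D$ tend to infinity, and use that $\TT$ has finite degrees. The maximum cut follows by sending the temperature to zero, as in the proof of Theorem~\ref{thm:lg}.
\end{proof}

\section{Conjectures on the limit}\label{sec:conj}

The spanning tree of Section~\ref{sec:cut} has $(1-2\theta)n+o(n)$ edges. When $\theta$ is close to $\frac12$, the encoding therefore changes only a small part of the dual graph. With a one-letter alphabet, Proposition~\ref{prop:general} shows that the dual of a uniform gluing has a limiting isoperimetric profile $I_{\rm cub}$.

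\begin{conj}
The map $\theta\mapsto I_\theta(\alpha)$ is continuous and strictly increasing for each $\alpha\in(0,1)$, and it tends to $I_{\rm cub}(\alpha)$ as $\theta\to\frac12$.
\end{conj}

Our arguments work up to factors $e^{o(n)}$ and give no rate of convergence. Theorem~\ref{thm:struct} suggests that fluctuations are nearly as small as in a configuration model.

\begin{conj}
If $G_n$ is $1$-Lipschitz for the edit distance, then $\mathrm{Var}\,G_n(\bT)\le n^{1+o(1)}$.
\end{conj}

\end{document}
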